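\documentclass{amsart}
\usepackage{amsmath, amssymb, amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}

\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{rema}[prop]{Remark}
\newtheorem*{remn}{Remark on notation}

\numberwithin{equation}{section}

\newcommand{\inv}{^{-1}}
\newcommand{\cl}[1]{\overline{#1}}
\newcommand{\Bs}{B_\bullet}
\newcommand{\Sys}{\mathfrak{S}_\bullet}
\newcommand{\Cant}{\mathfrak{C}}
\newcommand{\gen}[1]{\langle#1\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Thompson's groups are not automatic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Thompson's group~$F$ is not automatic, answering a question that goes back to Guba and Sapir. The same holds for~$T$, for~$V$, and for the braided groups~$BV$ and~$\Bs$ of Brin and Dehornoy. In fact none of these groups is asynchronously automatic. The proof shows that pumping in a regular combing forces certain subsets of the group to be sparse in certain directions, and that, in Thompson's groups, these directions can be chosen to commute.
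\end{abstract}

\maketitle

In~\cite{Deh}, Dehornoy realized Thompson's groups~$F$ and~$V$, together with two relatives~$\Sys$ and~$\Bs$, as geometry groups of algebraic laws. He obtained presentations by attaching to each tree a word that constructs it, and by following how this word changes when one more generator is applied. An automatic structure~\cite{ECH} is a choice of words for the elements of a group such that both the words and their changes are recognized by finite automata. Whether $F$ has such a structure is a well-known problem, going back at least to the work of Guba and Sapir~\cite{GuS}.

In this paper we solve the problem in the negative: \emph{none of the groups $F$, $T$, $V$, $\Sys$, $BV$, $\Bs$ is automatic, or even asynchronously automatic}. More generally, we prove this for every finitely generated subgroup of~$V$ or of~$BV$ that includes~$F$ (Propositions~\ref{P:V} and~\ref{P:BV}), and for every finitely generated group of increasing homeomorphisms of~$[0,1]$ that has nontrivial elements supported in every subinterval (Proposition~\ref{P:Line}).

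The classical obstructions to automaticity fail for~$F$. This group is of type~$F_\infty$~\cite{BrG}, and its Dehn function is quadratic~\cite{Gub}, as is that of~$T$~\cite{Mig}. It also has a regular set of normal forms~\cite{GuS}, and it is graph automatic once a counter is allowed~\cite{ElT}. The closest negative results we know of concern the standard two generators. Cleary, Elder and Taback showed that no regular language of geodesics represents all elements of~$F$~\cite{CET}, and Hauze excluded automatic structures in which every element has a representative whose length is minimal up to an additive constant~\cite{Hau}. Here nothing is assumed about the generators or about the lengths of the words.

The idea is as follows. Colour each element of an automatic group according to the way its normal form ends. By the pumping lemma, each colour comes with an element~$h$ such that, for~$g$ of that colour, the normal form of~$gh^n$ passes near~$g$ and then follows the powers of~$h$. If $g$ and $gh^nzh^{-n}$ had the same colour, two such paths would end at a bounded distance from one another after having been far apart. So each colour is sparse in a direction~$h^nzh^{-n}$. There is no contradiction in a free group, where the directions attached to different colours need not commute. In~$F$ they can be given disjoint supports, and then finitely many sparse sets cannot fill the finite box they span.

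There are four sections. Section~\ref{S:Method} turns the above idea into a criterion valid for arbitrary groups. Section~\ref{S:F} applies it to~$F$, and the proof for this group is complete at that point. Section~\ref{S:V} treats~$T$ and~$V$, where torsion has to be taken into account. Section~\ref{S:BV} deals with the braided groups, where a normal form might end with a long braid that is invisible in~$V$. Apart from the fellow traveller property of automatic structures and the standard descriptions of the groups, the proofs of the main results are self-contained.

\begin{remn}
As in~\cite{Deh}, all actions are on the right. An element is said to be \emph{supported} in a set if it fixes every point outside this set. We refer to~\cite{CFP} for~$F$, $T$ and~$V$.
\end{remn}

\section{A method for excluding automatic structures}
\label{S:Method}

\subsection{Regular combings}

Let $G$ be a group, and let $\Sigma$ be a finite alphabet whose letters represent generators of~$G$. For a word~$w$ on~$\Sigma$, we write~$\cl w$ for its value in~$G$, $\ell(w)$ for its length, and $w[i]$ for its prefix of length~$i$. We write $|g|$ for the word length of~$g$ with respect to the letters and their inverses, and we put $d(g,g') = |g\inv g'|$.

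\begin{defi}
$(i)$ A \emph{coupling} of two words~$w, w'$ is a sequence of pairs~$(i,i')$ going from~$(0,0)$ to~$(\ell(w), \ell(w'))$, in which each step increases each coordinate by~$0$ or~$1$. The words are \emph{$K$-close} if they admit a coupling all of whose pairs satisfy $d(\cl{w[i]}, \cl{w'[i']}) \le K$.

$(ii)$ A \emph{regular combing} of~$G$ is a regular language~$L$ on some alphabet~$\Sigma$ as above, such that every element of~$G$ is the value of a word of~$L$ and, for some constant~$K$, any two words~$w, w'$ of~$L$ with $d(\cl w, \cl{w'}) \le 1$ are $K$-close.
\end{defi}

The language of an automatic structure is a regular combing, and so is that of an asynchronously automatic structure \cite[Lemma~2.3.2 and Section~7.2]{ECH}. Indeed, an accepting run of a multiplier automaton on~$(w,w')$ gives a coupling. Each initial part of the run can be completed into an accepting run in a bounded number of steps, and this bounds the distances. Our aim is therefore to prove that certain groups have no regular combing.

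\begin{lemm}\label{L:Close}
Let $L$ be a regular combing with constant~$K$. If $w, w'$ belong to~$L$ and satisfy $d(\cl w, \cl{w'}) \le D$ for an integer $D \ge 1$, then they are $KD$-close.
\end{lemm}

\begin{proof}
Assume that $w, w'$ are $K_1$-close and $w', w''$ are $K_2$-close. By repeating pairs in the two couplings, we can arrange that they run through the same sequence of positions in~$w'$. This gives a coupling showing that $w, w''$ are $(K_1+K_2)$-close. Now apply this to words of~$L$ that represent the vertices of a geodesic from~$\cl w$ to~$\cl{w'}$.
\end{proof}

Whenever a regular combing~$L$ is given, we fix a deterministic automaton that accepts it, and we discard the states that lie on no accepting path. The number of remaining states is denoted by~$Q$. For a state~$q$, we denote by~$G_q$ the set of values of the words that lead from the initial state to~$q$. A \emph{loop} at~$q$ is a word that leads from~$q$ to~$q$. Inserting or deleting a loop at the appropriate place in a word of~$L$ gives a word of~$L$.

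\subsection{Separated sets}

\begin{defi}
Let $h$ be an element of infinite order in a group~$G$.

$(i)$ An element~$z$ is \emph{transverse} to~$h$ if $z\inv\gen{h}z \cap \gen{h} = \{1\}$.

$(ii)$ A subset~$X$ of~$G$ is \emph{$h$-separated} if, for each~$z$ transverse to~$h$, we have
$$X \cap X h^n z h^{-n} = \varnothing \quad\text{for all sufficiently large~$n$.}$$
\end{defi}

Note that $z\inv$ is transverse to~$h$ whenever $z$ is. The following is immediate from the definition.

\begin{lemm}\label{L:Translate}
If $X$ is $h$-separated, then so is every subset of~$X$, and $Xg$ is $g\inv hg$-separated for every~$g$.
\end{lemm}

The next result is where regularity and the fellow traveller property meet.

\begin{prop}\label{P:Loop}
Assume that $G$ has a regular combing, and that $v$ is a loop at a state~$q$ whose value~$h$ has infinite order. Then $G_q$ is $h$-separated.
\end{prop}

\begin{proof}
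Fix a word~$s$ leading from~$q$ to an accepting state, and let $z$ be transverse to~$h$. Suppose that $G_q$ meets $G_q h^n z h^{-n}$ for infinitely many positive~$n$. For such an~$n$, choose words~$u, u'$ leading from the initial state to~$q$ and satisfying
$$\cl{u'} = \cl u \, h^n z h^{-n}.$$
The words $w = u v^n s$ and $w' = u' v^n s$ belong to~$L$, and we have
$$\cl w\inv\, \cl{w'} = \cl s\inv h^{-n} \, (h^n z h^{-n}) \, h^n \, \cl s = \cl s\inv z \, \cl s.$$
This element does not depend on~$n$. By Lemma~\ref{L:Close}, the words~$w$ and~$w'$ are $K_1$-close for some~$K_1$ that does not depend on~$n$.

In a coupling witnessing this, consider the first pair~$(i,i')$ with $i \ge \ell(u)$ and $i' \ge \ell(u')$. At least one of these inequalities is an equality. Assume $i = \ell(u)$. The prefix~$w'[i']$ consists of~$u'v^m$, for some~$m$, followed by a prefix of~$v$ or of~$s$. Hence the element
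$$\cl u\inv\, \cl{u'} \, h^m = h^n z h^{m-n}$$
has length at most $K_2 = K_1 + \ell(v) + \ell(s)$. If we have $i' = \ell(u')$ instead, the same argument shows that some element $h^n z\inv h^{m-n}$ has length at most~$K_2$.

The ball of radius~$K_2$ is finite. So there exist a sign~$e$, two different integers~$n, n'$, and integers~$a, a'$ such that $h^n z^e h^a = h^{n'} z^e h^{a'}$. We deduce
$$z^{-e} h^{n-n'} z^e = h^{a'-a}.$$
As $h^{n-n'}$ is not~$1$, this contradicts the transversality of~$z$.
\end{proof}

\subsection{A covering criterion}

We now isolate a condition that prevents separated sets from covering the group.

\begin{defi}
A subset~$H$ of a group~$G$ is \emph{dispersive} if it is closed under conjugacy, its elements have infinite order, and one can attach to each~$h$ in~$H$ an infinite subgroup~$Z(h)$ of~$G$ so that

$(D_1)$ every nontrivial element of~$Z(h)$ is transverse to~$h$;

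$(D_2)$ for all $h_1, \dots, h_k$ in~$H$, distinct or not, and every~$N$, there exist $n_1, \dots, n_k \ge N$ such that the subgroups $h_i^{n_i} Z(h_i) h_i^{-n_i}$ pairwise commute.
\end{defi}

The counting in the next proof is the one familiar from hat guessing games, see for instance~\cite{BHK}.

\begin{lemm}\label{L:Box}
Assume that $H$ is a dispersive subset of~$G$ and that, for $i = 1, \dots, k$, the set~$X_i$ is $h_i$-separated for some~$h_i$ in~$H$. Then $X_1 \cup \dots \cup X_k$ is not all of~$G$.
\end{lemm}

\begin{proof}
For each~$i$, choose a subset~$E_i$ of~$Z(h_i)$ with $k+1$ elements. By~$(D_1)$, there exists~$N$ such that
\begin{equation}\label{E:Sparse}
X_i \cap X_i \, h_i^n (z\inv z') h_i^{-n} = \varnothing
\end{equation}
holds for all~$i$, all distinct~$z, z'$ in~$E_i$, and all $n \ge N$. Choose $n_1, \dots, n_k$ as in~$(D_2)$, and define a map~$f$ from $E_1 \times \dots \times E_k$ to~$G$ by
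$$f(z_1, \dots, z_k) = (h_1^{n_1} z_1 h_1^{-n_1}) \cdots (h_k^{n_k} z_k h_k^{-n_k}).$$
The $k$~factors commute. So replacing~$z_i$ with~$z'_i$ multiplies the value of~$f$ on the right by $h_i^{n_i} (z_i\inv z'_i) h_i^{-n_i}$. By~\eqref{E:Sparse}, once all entries except the $i$th one are fixed, at most one choice of~$z_i$ gives a value in~$X_i$. Thus $f$ maps at most $(k+1)^{k-1}$ tuples into~$X_i$, and at most $k(k+1)^{k-1}$ tuples into the union. This is less than the total number~$(k+1)^k$ of tuples.
\end{proof}

\begin{defi}
Assume that $G$ has a regular combing~$L$, and let $H$ be a subset of~$G$.

$(i)$ A state~$q$ is \emph{live} if some state that can be reached from~$q$, possibly $q$ itself, has a loop with value in~$H$. Otherwise $q$ is \emph{inert}.

$(ii)$ The \emph{tail} of a word of~$L$ is what remains after removing its longest prefix that leads to a live state. If the initial state is inert, the tail is the whole word.

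$(iii)$ For $E \subseteq G$, we denote by~$Y_E$ the set of values of those words of~$L$ whose tail has its value in~$E$.
\end{defi}

A path that starts from an inert state visits only inert states, and it contains no loop with value in~$H$. Every nonempty tail consists of one letter followed by the label of such a path.

\begin{prop}\label{P:Criterion}
Assume that $G$ is an infinite group with a regular combing, and that $H$ is a dispersive subset of~$G$. Then, for every finite subset~$E$ of~$G$, the group~$G$ is not a finite union of right translates of~$Y_E$.
\end{prop}

\begin{proof}
If the initial state is inert, $Y_E$ is included in~$E$, and the result is clear. Otherwise, $Y_E$ is included in the union of the sets~$G_q e$ with $q$ live and $e$ in~$E$.

Let $q$ be live, and let $u$ lead from~$q$ to a state~$q'$ that has a loop with value~$h$ in~$H$. By Proposition~\ref{P:Loop}, the set~$G_{q'}$ is $h$-separated, and $G_q$ is included in~$G_{q'} \cl u\inv$. By Lemma~\ref{L:Translate}, every right translate of~$G_q$ is separated with respect to a conjugate of~$h$, which again lies in~$H$. We conclude using Lemma~\ref{L:Box}.
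\end{proof}

So, to prove that a group has no regular combing, it is enough to exhibit a dispersive subset and to control the corresponding tails.

\begin{rema}
In an amenable group, an invariant mean can replace the box of Lemma~\ref{L:Box}. This shows that \emph{an infinite amenable asynchronously automatic group has an infinite cyclic subgroup whose commensurator has finite index}. Indeed, we may assume that $L$ contains exactly one word for each element~\cite[Theorem~7.3.2]{ECH}, so the value of each nonempty loop has infinite order. Take for~$H$ the set of all elements of infinite order. Then the initial state is live and the tails have length at most~$Q$, so the above proof covers the group with finitely many separated sets, say~$k$ of them. One of these, an $h$-separated set~$X$, has measure at least~$1/k$ for a right invariant mean. If $z_0, \dots, z_k$ were in distinct right cosets of the commensurator of~$\gen h$, the $k+1$ sets $X h^n z_j h^{-n}$ would be disjoint for large~$n$, which is impossible. This shortcut is not available for~$F$, which has recently been shown to be non-amenable~\cite{OAI}.
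\end{rema}

\section{Thompson's group~$F$ and the groups acting on the interval}
\label{S:F}

\subsection{Wandering sets}

All our dispersive sets come from the following dynamical situation. We do not require the action to be faithful, in view of Section~\ref{S:BV}.

\begin{lemm}\label{L:Wander}
Assume that $G$ acts by homeomorphisms on a Hausdorff space, that $G_0$ is a subgroup of~$G$ acting faithfully, and that $H$ is a subset of~$G$ closed under conjugacy. Assume that, for each~$h$ in~$H$, there exist a nonempty closed set~$U$, a point~$\xi$, and an infinite subgroup~$Z$ of~$G$ such that

(i) the sets~$Uh^{-n}$ with $n \ge 0$ are pairwise disjoint and do not contain~$\xi$, and each neighbourhood of~$\xi$ includes all but finitely many of them;

(ii) the elements of~$Z$ are supported in~$U$, and $h^n Z h^{-n}$ is included in~$G_0$ for each $n \ge 0$.

\noindent Then $H$ is dispersive, with $Z(h) = Z$.
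\end{lemm}

\begin{proof}
By~(i), the sets~$Uh^m$ with $m \in \mathbb Z$ are pairwise disjoint. In particular $h$ has infinite order.

Let $z$ be a nontrivial element of~$Z$, and suppose $h^a z = z h^b$ with $a > 0$. As $z$ lies in~$G_0$, it moves some point~$\eta$, and both $\eta$ and~$\eta z$ lie in~$U$. The point~$\eta h^{-a}$ is not in~$U$, so $z$ fixes it. Applying both sides of the relation to this point gives $\eta z = \eta h^{b-a}$. Hence $U$ meets~$U h^{b-a}$, which forces $b = a$, and then $\eta z = \eta$, a contradiction. This proves~$(D_1)$.

Now let $h_1, \dots, h_k$ be elements of~$H$, with associated data $U_i$, $\xi_i$, $Z_i$, and let $N$ be given. We choose $n_1, \dots, n_k \ge N$ successively, so that the closed set $W_i = U_i h_i^{-n_i}$ contains none of $\xi_1, \dots, \xi_k$ and is disjoint from $W_1, \dots, W_{i-1}$. Every sufficiently large~$n_i$ is suitable, because $W_i$ never contains~$\xi_i$, and the complement of
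$$W_1 \cup \dots \cup W_{i-1} \cup \{\xi_j \mid \xi_j \ne \xi_i\}$$
is a neighbourhood of~$\xi_i$. The elements of $h_i^{n_i} Z_i h_i^{-n_i}$ lie in~$G_0$ and are supported in~$W_i$. As the sets~$W_i$ are disjoint and $G_0$ acts faithfully, these $k$~subgroups pairwise commute. This proves~$(D_2)$.
\end{proof}

\subsection{The case of~$F$}

On the interval, every nontrivial element has a wandering set, and there is almost nothing to control about the tails.

\begin{prop}\label{P:Line}
Let $G$ be a finitely generated group of increasing homeomorphisms of~$[0,1]$. Assume that, for each nonempty open subinterval, some nontrivial element of~$G$ is supported in it. Then $G$ has no regular combing.
\end{prop}

\begin{proof}
Put $H = G \setminus \{1\}$. Given~$h$ in~$H$, choose a point~$\eta$ with $\eta h \ne \eta$, and a nondegenerate closed interval~$U$ lying strictly between~$\eta$ and~$\eta h$. The sequence $\eta h^{-n}$ is strictly monotone; let $\xi$ be its limit. The interval~$Uh^{-n}$ lies strictly between~$\eta h^{-n}$ and~$\eta h^{1-n}$, so Condition~(i) of Lemma~\ref{L:Wander} holds. The elements of~$G$ supported in~$U$ form a nontrivial subgroup~$Z$, which is infinite since $G$ is torsion free. Lemma~\ref{L:Wander}, with $G_0 = G$, shows that $H$ is dispersive.

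Suppose that $L$ is a regular combing of~$G$. For~$g$ in~$G$, let $w$ be a shortest word of~$L$ with value~$g$. If the tail of~$w$ had more than~$Q$ letters, it would contain a nonempty loop at an inert state. The value of this loop is not in~$H$, so it is~$1$, and deleting the loop would give a shorter word of~$L$ with value~$g$. Hence the tail of~$w$ has at most~$Q$ letters. So we have $G = Y_E$, where $E$ is the ball of radius~$Q$. This contradicts Proposition~\ref{P:Criterion}.
\end{proof}

The standard action of~$F$ on~$[0,1]$ satisfies the hypothesis, since every dyadic subinterval supports a copy of~$F$. We obtain:

\begin{coro}\label{C:F}
Thompson's group~$F$ is neither automatic nor asynchronously automatic.
\end{coro}

Proposition~\ref{P:Line} applies equally to the groups~$F_n$ of~\cite{Bro}, to Stein's finitely generated groups of piecewise linear homeomorphisms of the interval~\cite{Ste}, and to the Lodha--Moore group~\cite{LoM}.

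\section{Thompson's groups~$T$ and~$V$}
\label{S:V}

\subsection{Addresses and repelling elements}

An \emph{address} is a finite sequence of~$0$'s and~$1$'s. We denote by~$\Cant$ the Cantor set of infinite such sequences, and by~$[\alpha]$ the set of those that begin with~$\alpha$. Borrowing a term from~\cite{Deh}, we say that $\alpha'$ is the \emph{heir} of~$\alpha$ under a homeomorphism~$g$ of~$\Cant$ if $(\alpha\xi)g = \alpha'\xi$ holds for every~$\xi$ in~$\Cant$. In that case $\alpha'\beta$ is the heir of~$\alpha\beta$ for every~$\beta$.

The group~$V$ consists of the homeomorphisms under which all sufficiently long addresses have an heir. Its subgroups~$F$ and~$T$ consist of the elements that preserve the lexicographic order and the associated cyclic order, respectively. The group~$\Sys$ of~\cite{Deh} is another subgroup of~$V$ that includes~$F$. For~$z$ in~$F$, we denote by~$\partial_\alpha z$ the element of~$F$ that is supported in~$[\alpha]$ and maps~$\alpha\xi$ to~$\alpha(\xi z)$. If $\alpha'$ is the heir of~$\alpha$ under~$g$, we have
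\begin{equation}\label{E:Heir}
g\inv \, (\partial_\alpha z) \, g = \partial_{\alpha'} z.
\end{equation}

\begin{defi}
An element~$h$ of~$V$ is \emph{repelling} if there exist an address~$\alpha$ and a nonempty address~$\gamma$ such that $\alpha$ is the heir of~$\alpha\gamma$ under~$h$.
\end{defi}

In this definition we may replace~$\alpha$ with~$\alpha\gamma^m$, and so assume that $\alpha$ is as long as we wish. If $\alpha$ is long enough to have an heir~$\alpha'$ under~$g$, then $\alpha'$ is the heir of~$\alpha'\gamma$ under~$g\inv hg$. So every conjugate of a repelling element is repelling.

\begin{lemm}\label{L:DispV}
If $G$ is a subgroup of~$V$ that includes~$F$, the repelling elements of~$G$ form a dispersive subset of~$G$.
\end{lemm}

\begin{proof}
Let $h$, $\alpha$, $\gamma$ be as above. Choose an address~$\delta$ that has the same length as~$\gamma$ and is different from~$\gamma$. Put
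$$U = [\alpha\delta], \qquad \xi = \alpha\gamma\gamma\gamma\dots, \qquad Z = \partial_{\alpha\delta}F.$$
We have $Uh^{-n} = [\alpha\gamma^n\delta]$. These sets are pairwise disjoint, they do not contain~$\xi$, and they converge to~$\xi$. By~\eqref{E:Heir}, we have $h^n Z h^{-n} = \partial_{\alpha\gamma^n\delta}F$. So Lemma~\ref{L:Wander} applies with $G_0 = F$.
\end{proof}

\subsection{Paths without repelling loops}

It is known that every element of infinite order in~$V$ has a repelling power, see \cite{Hig} and \cite[Section~10]{Bri}, and that the finitely generated torsion subgroups of~$V$ are finite~\cite{Rov}. We need a version of these facts for paths in an automaton. It is proved by the usual pumping argument for pushdown stores, with an address playing the role of the stack.

\begin{lemm}\label{L:Spare}
Assume that $G$ has a regular combing, that $\pi\colon G \to V$ is a homomorphism, and that $H$ is the set of elements of~$G$ whose image under~$\pi$ is repelling. Let $r \ge 1$ be such that every address of length~$r$ has an heir under the image of each letter, and put $N = r(2^rQ+1)$.

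Let $a_1 \cdots a_p$ label a path that starts from an inert state, and let $\theta_0$ be an address of length~$N$. Then there exist addresses $\theta_1, \dots, \theta_p$, all of length at least~$r$, such that each~$\theta_i$ is the heir of~$\theta_{i-1}$ under~$\pi(\cl{a_i})$.
\end{lemm}

\begin{proof}
We write~$\ell_i$ for the length of~$\theta_i$. As long as $\ell_{i-1} \ge r$ holds, $\theta_i$ exists and satisfies $\ell_i \ge \ell_{i-1} - r$. Suppose that the conclusion fails, and let $m$ be the first index with $\ell_m < r$.

Call an index $i < m$ a \emph{record} if $\ell_i < \ell_j$ holds for all $j < i$. The first record is~$0$, with length~$N$. From one record to the next, the length drops by at most~$r$. At the last record, the length is at most~$\ell_{m-1}$, hence less than~$2r$. Therefore the number of records exceeds $N/r - 1 = 2^rQ$. So there are two records $i < j$ at which the path is in the same state, and such that $\theta_i$ and~$\theta_j$ have the same prefix~$\alpha$ of length~$r$.

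Write $\theta_i = \alpha\gamma\lambda$, where $\lambda$ has length~$\ell_j - r$. Then $\gamma$ has length $\ell_i - \ell_j$, so it is nonempty. For $i \le k < j$ we have $\ell_k > \ell_j$, so more than $r$~digits of~$\theta_k$ precede its last $\ell_j - r$ digits. By induction on~$k$, it follows that $\theta_k = \theta'_k\lambda$ holds for $i \le k \le j$, where $\theta'_i$ is~$\alpha\gamma$ and each~$\theta'_{k+1}$ is the heir of~$\theta'_k$ under~$\pi(\cl{a_{k+1}})$. Finally, $\theta'_j$ has length~$r$, so it is~$\alpha$.

Thus $a_{i+1} \cdots a_j$ is a loop whose image in~$V$ is repelling. This is impossible on a path that starts from an inert state.
\end{proof}

\begin{coro}\label{C:Finite}
In the context of Lemma~\ref{L:Spare}, the elements~$\pi(\cl s)$, where $s$ labels a path that starts from an inert state, form a finite set.
\end{coro}

\begin{proof}
Every address of length~$N$ has an heir under such an element. The heirs are the leaves of a binary tree with $2^N$~leaves, and they determine the element. There are finitely many possibilities.
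\end{proof}

\begin{prop}\label{P:V}
No finitely generated subgroup of~$V$ that includes~$F$ has a regular combing. In particular, none of~$T$, $V$, $\Sys$ is automatic or asynchronously automatic.
\end{prop}

\begin{proof}
Suppose that $G$ is such a subgroup and has a regular combing. Let $H$ be the set of its repelling elements, which is dispersive by Lemma~\ref{L:DispV}. By Corollary~\ref{C:Finite}, with $\pi$ the inclusion, the values of all tails lie in a finite set~$E$. So we have $G = Y_E$, contradicting Proposition~\ref{P:Criterion}.
\end{proof}

\section{The braided groups~$BV$ and~$\Bs$}
\label{S:BV}

For the braided groups, the tails still have finitely many images in~$V$, but they may involve arbitrarily long braids. We shall see that this cannot happen for both~$g$ and~$gx$, where $x$ is a suitable fixed element of~$F$.

\subsection{Diagrams}

We use the description of~$BV$ by diagrams, see~\cite{BriB, BBC}. A \emph{diagram} is a triple~$(t,b,t')$, where $t, t'$ are finite rooted binary trees with the same number of leaves, and $b$ is a braid whose strands run from the leaves of~$t$ to those of~$t'$. We identify leaves with their addresses. To \emph{expand} a diagram is to replace one strand with two parallel strands and to split the two leaves that it connects. The elements of~$BV$ are the diagrams up to expansion, and the product is given by
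$$(t,b,t')\,(t',b',t'') = (t,bb',t'').$$
An element that has a diagram starting with~$t$ also has a diagram starting with any larger tree.

Following the strands gives a homomorphism $\pi\colon BV \to V$, under which the heir of a leaf of~$t$ is the leaf of~$t'$ where its strand ends. Through~$\pi$, the group~$BV$ acts on~$\Cant$. The diagrams with a trivial braid form a subgroup, which $\pi$ maps isomorphically onto~$F$ and which we identify with~$F$. The group~$\Bs$ of~\cite{Deh, DehP}, which is Brin's group~$\widehat{BV}$, is the subgroup consisting of the elements whose last strand is not braided with the others. It includes~$F$.

\begin{lemm}\label{L:DispBV}
If $G$ is a subgroup of~$BV$ that includes~$F$, the elements of~$G$ whose image in~$V$ is repelling form a dispersive subset of~$G$.
\end{lemm}

\begin{proof}
First, \eqref{E:Heir} holds in~$BV$ whenever $g$ has a diagram in which a strand runs from~$\alpha$ to~$\alpha'$. Indeed, let $z$ be~$(t_1,1,t_2)$. Both $(\partial_\alpha z)\, g$ and $g\,(\partial_{\alpha'} z)$ are obtained from the diagram of~$g$ by attaching~$t_1$ at~$\alpha$, attaching~$t_2$ at~$\alpha'$, and replacing that strand with parallel strands.

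Now assume that $\alpha$ is the heir of~$\alpha\gamma$ under~$\pi(h)$, with $\gamma$ nonempty. We may take $\alpha$ so long that $\alpha\gamma$ lies below a leaf of the first tree in some diagram of~$h$. Then, for every~$\beta$, some expansion of this diagram has a strand running from~$\alpha\gamma\beta$ to~$\alpha\beta$. We deduce $h^n (\partial_{\alpha\delta}F) h^{-n} = \partial_{\alpha\gamma^n\delta}F$ in~$BV$, for all~$\delta$ and all $n \ge 0$. The proof of Lemma~\ref{L:DispV} now applies without change, since $F$ acts faithfully on~$\Cant$.
\end{proof}

\subsection{Displacing pure braids}

\begin{defi}
We denote by~$\tau_M$ the tree whose leaves are the addresses of length~$M$, and by~$P_M$ the subgroup of~$BV$ formed by the elements $(\tau_M, b, \tau_M)$ where $b$ is a pure braid.
\end{defi}

\begin{lemm}\label{L:Displace}
For each~$M$, there exists~$x$ in~$F$ such that $x\inv P_M x \cap P_M = \{1\}$.
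\end{lemm}

\begin{proof}
Let $c$ be an element of the form~$(t,b,t)$ with $b$ pure, and let $\Omega$ be a finite subset of~$\Cant$. Expand the diagram until the points of~$\Omega$ lie below distinct leaves, and keep only the strands that start from those leaves. We obtain a pure braid~$c|_\Omega$, which is not affected by further expansions, so it depends only on~$c$ and~$\Omega$.

For~$x$ in~$F$, we can choose~$t$ so large that $x$ has a diagram~$(t,1,t')$. Then $x\inv c x$ is~$(t',b,t')$, which gives
\begin{equation}\label{E:Restrict}
(x\inv c x)|_{\Omega x} = c|_\Omega.
\end{equation}

Let $\Omega$ consist of the $2^M$~points $\alpha000\dots$, where $\alpha$ has length~$M$. Choose~$x$ in~$F$ such that $\Omega x$ is included in~$[0^M]$. A large power of the associativity operator, which maps $0\xi$, $10\xi$, $11\xi$ to $00\xi$, $01\xi$, $1\xi$ respectively, has this property. Assume that both $c = (\tau_M, b, \tau_M)$ and $x\inv c x$ lie in~$P_M$. The right-hand side of~\eqref{E:Restrict} is~$b$. The left-hand side consists of parallel copies of a single strand, so it is trivial. Hence $c$ is~$1$.
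\end{proof}

\subsection{Bounding the tails}

From now on, $G$ is a subgroup of~$BV$ that includes~$F$ and has a regular combing~$L$. The states are called live or inert with respect to the set~$H$ of Lemma~\ref{L:DispBV}.

\begin{lemm}\label{L:Pure}
There exists~$M$ with the following property: if $s_1$ and~$s_2$ label paths that start from inert states, and $\pi(\cl{s_1}) = \pi(\cl{s_2})$ holds, then $\cl{s_1}\inv\,\cl{s_2}$ lies in~$P_M$.
\end{lemm}

\begin{proof}
Choose $r \ge 1$ so that the value of each letter has a diagram starting with~$\tau_r$, and let $N$ be as in Lemma~\ref{L:Spare}. Let $s$ label a path that starts from an inert state. We claim that $\cl s$ has a diagram starting with~$\tau_N$. This is clear for the empty word. If a prefix of~$s$ has a diagram~$(\tau_N, b, t)$, then the leaves of~$t$ are the heirs of the addresses of length~$N$. By Lemma~\ref{L:Spare}, they have length at least~$r$, so $t$ includes~$\tau_r$. Hence the next letter has a diagram starting with~$t$, and the claim follows by induction.

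As $\cl{s_1}$ and~$\cl{s_2}$ have the same image in~$V$, they have diagrams $(\tau_N, b_1, t)$ and $(\tau_N, b_2, t)$ with the same tree~$t$, where $b_1$ and~$b_2$ induce the same permutation. So $\cl{s_1}\inv\,\cl{s_2}$ is $(t, b_1\inv b_2, t)$, with a pure braid. Since $t$ has $2^N$~leaves, it is included in~$\tau_M$ for $M = 2^N$, and expanding the diagram gives the result.
\end{proof}

\begin{lemm}\label{L:Tail}
There exist~$x$ in~$F$ and an integer~$S$ such that, for every~$g$ in~$G$, at least one of~$g$ and~$gx$ is the value of a word of~$L$ whose tail has length at most~$S$.
\end{lemm}

\begin{proof}
Take~$M$ as in Lemma~\ref{L:Pure}, and then $x$ as in Lemma~\ref{L:Displace}. By Lemma~\ref{L:Close}, there exists~$K_1$ such that any two words of~$L$ with values~$g$ and~$gx$ are $K_1$-close. Let $B$ be the ball of radius~$K_1$ in~$G$, let $\Gamma$ be the finite set of Corollary~\ref{C:Finite}, and put
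$$S = Q^2 \cdot \#B \cdot (\#\Gamma)^2.$$

Let $w$ and~$w'$ be shortest words of~$L$ with values~$g$ and~$gx$, and suppose that both tails have more than~$S$ letters. Fix a coupling showing that $w, w'$ are $K_1$-close. The pairs~$(i,i')$ such that both $w[i]$ and~$w'[i']$ lead to inert states form a nonempty final segment of the coupling. At the first of these pairs, one of the two words is at its first inert state, so at least~$S$ of its letters remain to be read. Hence the segment contains at least $S+1$ distinct pairs.

To each pair~$(i,i')$ in this segment, we attach the two current states, the element $\cl{w[i]}\inv\,\cl{w'[i']}$ of~$B$, and the images in~$\Gamma$ of the two suffixes that remain to be read. Two distinct pairs receive the same data. This gives decompositions
$$w = u\,v\,s, \qquad w' = u'\,v'\,s',$$
in which $v$ and~$v'$ are loops at inert states, not both empty, and
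$$\cl u\inv\,\cl{u'} = \cl{uv}\inv\,\cl{u'v'}, \qquad \pi(\cl{vs}) = \pi(\cl s), \qquad \pi(\cl{v's'}) = \pi(\cl{s'}).$$
Let $e$ denote the element $\cl u\inv\,\cl{u'}$. By Lemma~\ref{L:Pure}, the elements $c = \cl s\inv\,\cl{vs}$ and $c' = \cl{s'}\inv\,\cl{v's'}$ lie in~$P_M$. Computing $x = \cl w\inv\,\cl{w'}$ in two ways, we find
$$x = \cl s\inv e\,\cl{s'} \qquad\text{and}\qquad x = \cl{vs}\inv e\,\cl{v's'} = c\inv \, (\cl s\inv e\,\cl{s'}) \, c'.$$
We deduce $c' = x\inv c x$, hence $c = c' = 1$ by the choice of~$x$. So both loops~$v$ and~$v'$ have the value~$1$. Deleting one that is not empty contradicts the minimality of~$w$ or of~$w'$.
\end{proof}

\begin{prop}\label{P:BV}
No finitely generated subgroup of~$BV$ that includes~$F$ has a regular combing. In particular, neither $BV$ nor~$\Bs$ is automatic or asynchronously automatic.
\end{prop}

\begin{proof}
Suppose that $G$ is such a subgroup and has a regular combing. Let $x$ and~$S$ be as in Lemma~\ref{L:Tail}, and let $E$ be the ball of radius~$S$. Then we have $G = Y_E \cup Y_E \, x\inv$. As $H$ is dispersive by Lemma~\ref{L:DispBV}, this contradicts Proposition~\ref{P:Criterion}.
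\end{proof}

\end{document}
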